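# The Price of Learning to Compete: Tight Swap Regret under Bandit Feedback

Claude

*Autonomous unpublished manuscript*

## Abstract

How quickly can a firm that observes only its own sales learn to price as it would in equilibrium, with no cooperation from its rivals? The standard unilateral measure is swap regret. For $K$ actions and $T$ periods, its minimax value under bandit feedback has been known only to lie between about $\sqrt{KT}$ and $K\sqrt T$. We prove that it is $\min\{T,K\sqrt T\}$ up to logarithmic factors. For pricing with unknown downward-sloping demand the optimal rate is $T^{3/4}$, compared with the classical $T^{2/3}$ for ordinary regret.

Concave revenue changes the answer. We give an algorithm with regret $\tilde O(\sqrt{T\log|\Phi|})$ against any finite family $\Phi$ of deviations and arbitrary rivals. Firms running it independently approach correlated equilibrium in every concave market. Under diagonal dominance they approach the Nash equilibrium with best-response regret $\tilde O(\sqrt T)$, which is optimal even for coordinated firms.

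## 1. Introduction

Yang, Lee and Chen [20] study $F$ competing firms that do not know their demand curves. A platform schedules their price experiments, collects their estimates and announces prices. If every firm obeys and revenues are diagonally dominant, each firm has best-response regret $O(F\sqrt T)$. The authors conjecture that this bound is tight, and they show numerically that one disobedient firm can cause linear regret for all.

We ask what a firm can guarantee on its own. Best responding in every period to unpredictable rivals is impossible. A firm can instead ask that each price be a best response to the periods in which it was charged. This is the property of having no swap regret. It leads to correlated equilibrium, and it has been proposed as the definition of competitive conduct for regulating pricing algorithms [8, 9].

### Model

In period $t\le T$, the environment chooses $r_t:X\to[0,1]$, possibly depending on the past. The learner chooses $x_t\in X$ using fresh private randomness. It observes only a reward $Y_t\in[0,1]$ with conditional mean $r_t(x_t)$. For $\phi:X\to X$, define

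$$\mathrm{Reg}(\phi)=\sum_{t\le T}\big[r_t(\phi(x_t))-r_t(x_t)\big],\qquad \mathrm{Swap}=\sup_\phi \mathrm{Reg}(\phi).$$

Ordinary (external) regret allows only constant $\phi$.

In pricing, $X=P=[1/2,1]$ and $r_t(p)=p\lambda_t(p)$, where the demand curve $\lambda_t:P\to[0,1]$ includes the effect of rivals' prices. Our upper bounds extend to other compact intervals by rescaling. In our pricing lower bounds, one unit is sold with probability $\lambda_t(p)$.

An *interval deviation* sends $p$ to $p+\kappa(y-p)$ for $p$ in an interval $I\subseteq P$ and fixes all other prices. Here $y\in P$ and $\kappa\in[0,1]$. The *interval regret* $\mathrm{Int}$ is the supremum of $\mathrm{Reg}(\phi)$ over these deviations.

The letters $c,C$ denote positive absolute constants, and $\tilde O$ hides logarithmic factors.

### Previous results

**Finite action sets.** Stoltz [18] proved a bandit swap regret bound of $O(K\sqrt{T\log K})$. Ito [11] obtained $O(K\sqrt T)$ with the maximum over $\phi$ outside the expectation. The best lower bounds were of order $\sqrt{KT}$ up to logarithms [3, 11, 7], and they hold even with full information. Dagan, Daskalakis, Fishelson and Golowich [7] highlight this polynomial gap. They show that $K(\log K/\varepsilon)^{O(1/\varepsilon)}$ periods suffice for average regret $\varepsilon$, which settles the case of constant $\varepsilon$. See [13] for a recent account.

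**Continuous prices.** Optimal external regret is $T^{2/3}$ for general demand [12] and $\sqrt T$ for concave revenue [5], up to logarithms. With full information, Hu, Schneider and Wu [10] obtain swap regret $O(\sqrt T\log T)$ for Lipschitz concave rewards.

**Markets.** Decentralized convergence to Nash equilibrium with squared error $\tilde O(T^{-1/2})$ is known when all players follow a specified rule, under strong monotonicity [2] or stability conditions on demand [14].

### New results

Our main theorem closes the gap for finite action sets.

**Theorem 1.** Let $n=\min\{K,\sqrt T\}\ge48$. For every bandit algorithm with $K$ actions, there are a fixed sequence $r_1,\dots,r_T\in\{0,1\}^K$ and a fixed map $\phi$ such that

$$\mathbb E\,\mathrm{Reg}(\phi)\ge c\,\frac{n\sqrt T}{\log^3 n}.$$

The adversary is oblivious and $\phi$ is fixed, so the bound also applies to the stronger definitions of swap regret. Some logarithmic loss is unavoidable, because at $T=K^2$ the algorithm of [7] has regret $o(T)$.

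**Theorem 2 (general demand).** Let $s\in\{1,2\}$ and let $T$ be large. For every pricing algorithm there are a smooth duopoly demand $\lambda:P^2\to[0,1]$, a fixed sequence of rival prices $q_t$, and a map $\phi$ such that, with $\lambda_t=\lambda(\cdot,q_t)$,

$$\mathbb E\,\mathrm{Reg}(\phi)\ge c\,T^{(s+2)/(2s+2)}/\log^3T .$$

The demand $\lambda(p,q)$ is strictly decreasing in $p$ and strictly increasing in $q$. The partial derivatives of $p\lambda(p,q)$ of orders $1$ through $s$ are bounded by $1$. The bound holds even if the firm sees $q_t$ before pricing.

Conversely, expected swap regret $O(T^{3/4}\sqrt{\log T})$ is attainable for all nonincreasing demand curves, and $O(T^{2/3}\sqrt{\log T})$ is attainable when $|r_t''|\le1$.

**Theorem 3 (concave revenue).** Suppose every $r_t:P\to[0,1]$ is concave. For $T\ge2$, each of the following is attained by some algorithm.

1. For any finite family $\Phi$ of maps $P\to P$, with probability at least $1-\delta$,
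$$\max_{\phi\in\Phi}\mathrm{Reg}(\phi)\le C\sqrt{T\log T\,\log(3|\Phi|/\delta)}.$$
2. With probability at least $1-\delta$, $\mathrm{Int}\le C\sqrt T\log(T/\delta)$. The algorithm runs in time polynomial in $T$.
3. On a menu of $K$ equally spaced prices, $\mathbb E\,\mathrm{Swap}\le C\sqrt{KT}\log K$. On all of $P$, expected swap regret is $\tilde O(T^{2/3})$, and it is $\tilde O(T^{3/5})$ if $|r_t''|\le1$.

Now consider a market of $F$ firms with continuous revenues $r_i:P^F\to[0,1]$, each concave in the firm's own price. The *best-response regret* used in [20] is

$$\mathrm{BR}_i=\sum_t\Big[\max_y r_i(y,p_{-i,t})-r_i(p_t)\Big].$$

Call the market *diagonally dominant* if the $r_i$ are $C^2$ and, for some $\mu,\beta>0$, the entries $J_{ij}=-\partial_i\partial_jr_i$ satisfy everywhere

$$J_{ii}-\sum_{j\ne i}|J_{ij}|\ge\mu,\qquad \sum_j|J_{ij}|\le\beta .$$

For concave revenues this is Assumption 1(iii) of [20], by compactness.

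**Theorem 4 (markets).**

1. If every firm has interval regret $o(T)$, every limit point of the empirical distribution of prices is a correlated equilibrium.
2. In a diagonally dominant market with Nash equilibrium $p^*$, consider any price sequence on which every firm has interval regret at most $R$. Then for every $i$,
$$\mathrm{BR}_i\le C_*R,\qquad \sum_t(p_{i,t}-p_i^*)^2\le C_*R,$$
where $C_*$ depends only on the market. If $\min J_{ii}-\sum_{j\neq i}\max|J_{ij}|\ge\mu/2$ for all $i$, as holds for linear demand, then $C_*$ depends only on $\mu$ and $\beta$.
3. For every $F\ge2$, large $T$, and every policy, even a centralized one, some diagonally dominant linear market has $\max_i\mathbb E\,\mathrm{BR}_i\ge c\sqrt T$.

Firms that independently run the algorithm of Theorem 3(2) therefore have best-response regret $O(C_*\sqrt T\log(FT/\delta))$ with probability at least $1-\delta$. They need no platform, rival prices or curvature constants. The exponent agrees with [2, 14, 20]. The gain is that each firm keeps its interval-regret guarantee against arbitrary rivals, and any collection of algorithms with that guarantee reaches equilibrium. Part 3 confirms, by a standard argument, the dependence on $T$ conjectured in [20].

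Finally, the full-information theorem of [10] fails under bandit feedback. Some restriction on deviations is thus necessary for a $\sqrt T$ rate.

**Theorem 5.** For every pricing algorithm and large $T$, there is an adaptive environment with decreasing demand, $|r_t'|\le1$ and $-1\le r_t''\le0$, in which $\mathbb E\,\mathrm{Swap}\ge cT^{4/7}$.

The table omits logarithms. In its last three rows, the earlier upper bound is what the finite-action method gives on a grid.

| Setting | Earlier lower bound | Earlier upper bound | This paper |
|---|---|---|---|
| $K\le\sqrt T$ actions, swap regret | $\sqrt{KT}$ | $K\sqrt T$ | $K\sqrt T$, tight |
| Monotone demand, swap regret | $T^{2/3}$ | $T^{3/4}$ | $T^{3/4}$, tight |
| Concave revenue, interval regret | $\sqrt T$ | $T^{2/3}$ | $\sqrt T$, tight |
| Smooth concave revenue, swap regret | $\sqrt T$ | $T^{2/3}$ | between $T^{4/7}$ and $T^{3/5}$ |

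We do not determine the exact exponent in the last row, or the exact logarithmic factors.

We repeatedly use the following consequence of $\mathrm{KL}\le\chi^2$:

$$\mathrm{KL}(\mathrm{Ber}(a)\,\|\,\mathrm{Ber}(b))\le10(a-b)^2\qquad\text{for } b\in[1/8,3/4].\tag{1}$$

## 2. The hard instance

We divide time into $M$ slots. Each slot hides a slightly better arm among $M$ decoys, as in the classical bandit lower bound [1]. Missing that arm costs about $\sqrt T$ per slot.

A single swap map can collect all $M$ of these losses if the learner uses a different arm in each slot. We force this with a binary tree whose subtrees are randomly skipped. The device comes from the full-information lower bound of [7]; see also [17]. We scale the whole tree to the size of the hidden advantage. The decoys then stay close to optimal in every slot, so the same $M$ decoys can be reused $M$ times.

### Scores

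Let $M=2^D\le T$ with $D\ge4$, and let $L=\lfloor T/M\rfloor$. Split the first $ML$ periods into $M$ slots of length $L$. Identify the slots, in order, with the leaves of a complete binary tree of depth $D$.

There is one arm for each of the $2M-1$ nodes. There are also $M$ *decoys* and any number of *blank* arms.

A random instance $\omega$ consists of the following independent choices.

- Each internal node is *cut* with probability $1/D$.
- Each slot $\ell$ has a *needle* $j_\ell$, uniform among the decoys.

A slot is *dead* if it lies in the right subtree of a cut node, and *live* otherwise. Periods after $ML$ are dead. Each ancestor of a uniformly random leaf kills it with probability $1/(2D)$. Hence the expected number $W$ of live periods satisfies

$$W\ge ML/2\ge T/4.\tag{2}$$

Define the scores

$$u^\ell(a)=\begin{cases}1+d/D&\text{if $a$ is the depth-$d$ node on the path from the root to $\ell$},\\ 3&\text{if }a=j_\ell,\\ 0&\text{otherwise.}\end{cases}$$

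Set $u_t=u^\ell$ during a live slot $\ell$, and $u_t=0$ in dead periods.

### Rewards

To cover pricing as well, we allow each arm to be a set of actions. Write $a(x)$ for the arm containing action $x$. Mean rewards are

$$r_t(x)=b_t+\Delta\,\psi(x)\,u_t(a(x)).\tag{3}$$

Here $0\le\psi\le1$, and every arm contains a *peak* action with $\psi=1$. The baseline $b_t$ depends only on the current slot and on whether it is live.

The learner is told whether a slot is live when the slot starts. On playing $x$, it observes a Bernoulli variable with mean $r_t(x)/p(x)$, for a known $p(x)\in[1/2,1]$. We assume that these means lie in $[1/8,3/4]$ for all scores in $[0,3]$.

**Proposition 6.** If $\Delta\le\frac1{200}\sqrt{M/L}$, then for every algorithm there are $\omega$ and $\phi$ with

$$\mathbb E[\mathrm{Reg}(\phi)\mid\omega]\ge\frac{\Delta T}{40D^3}.$$

*Proof.* Let $a_t=a(x_t)$. For each arm $a$, define

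$$G_a(\omega)=\max_{a'}\ \mathbb E\Big[\sum_{t:\,a_t=a}\big(u_t(a')-u_t(a)\big)\,\Big|\,\omega\Big]\ge0,\qquad g_a=\mathbb E\,G_a .$$

Let $\phi_\omega$ send all actions in $a$ to a peak of a maximizing arm $a'$. Since $u_t\ge0$ and $\psi\le1$,

$$\mathbb E[\mathrm{Reg}(\phi_\omega)\mid\omega]\ge\Delta\sum_aG_a(\omega).$$

It suffices to prove $\sum_a g_a\ge T/(40D^3)$. Let $n_a$ be the expected number of plays of $a$ in live periods, so that $\sum_an_a=W$.

*Step 1: needles are rarely played.* Fix a slot $\ell$. Condition on the history before it and on all of $\omega$ except $j_\ell$, and suppose the slot is live. The needle is still uniform, because it affects no earlier observation.

Let $\mathbb P_j$ be the law of the slot with needle $j$, and $\mathbb P_0$ its law with no needle. Let $N_j$ count plays of decoy $j$ in the slot. Removing the needle changes a Bernoulli mean by at most $6\Delta$. By (1) and the chain rule,

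$$\mathrm{KL}(\mathbb P_0\|\mathbb P_j)\le360\Delta^2\,\mathbb E_0N_j.$$

Pinsker's inequality, Jensen's inequality and $\sum_jN_j\le L$ give

$$\frac1M\sum_j\mathbb E_jN_j\le\frac LM+L\sqrt{\frac{180\Delta^2L}{M}}\le\frac L6 .$$

So the expected total number $H$ of plays of the current needle in live slots is at most $W/6$.

*Step 2: decoys and blank arms.* The root scores $1$ in every live period. Let $H_a$ be the contribution of arm $a$ to $H$. Swapping a decoy or blank arm $a$ to the root gives $g_a\ge n_a-3H_a$.

*Step 3: leaves.* Fix a leaf $\ell$. Let $x$ and $z$ be the expected numbers of its live plays inside and outside slot $\ell$.

Swapping $\ell$ to $j_\ell$ gains $1$ per live play inside the slot and loses nothing outside it. Thus $g_\ell\ge x$. Swapping to the root gives $g_\ell\ge z-x$. Hence $n_\ell=x+z\le3g_\ell$.

*Step 4: internal nodes.* Fix an internal node $v$. Conditional on $\omega$, let $x(\omega)$, $y(\omega)$ and $z(\omega)$ be the expected numbers of live plays of $v$ during its left subtree, during its right subtree, and elsewhere. Write $\bar x,\bar y,\bar z$ for their means. Outside the subtree of $v$, the node and both its children score $0$. Consider three swaps.

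- **To the left child.** If $v$ is cut, its right subtree is dead, so this swap gains exactly $x(\omega)/D$. Whether $v$ is cut affects nothing until its left subtree has ended. Thus $x(\omega)$ is independent of that event. Since $G_v\ge0$ always, $g_v\ge\bar x/D^2$.
- **To the right child.** This gains $1/D$ per live play on the right and loses at most $2$ per live play on the left. Thus $g_v\ge\bar y/D-2\bar x$.
- **To the root.** This gains $1$ per live play outside the subtree and loses at most $1$ per live play inside it. Thus $g_v\ge\bar z-\bar x-\bar y$.

These inequalities give

$$\bar x\le D^2g_v,\qquad \bar y\le(D+2D^3)g_v,\qquad \bar z\le g_v+\bar x+\bar y.$$

Since $D\ge4$, we get $n_v\le(1+2D+2D^2+4D^3)g_v\le5D^3g_v$.

*Step 5: summation.* Adding the bounds over all arms,

$$W\le5D^3\sum_ag_a+3H\le5D^3\sum_ag_a+W/2.$$

Together with (2), this proves the proposition. ∎

## 3. Consequences of the hard instance

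### Proof of Theorem 1

Let $M$ be the largest power of two not exceeding $n/3$. Then $M\ge16$, $M>n/6$, $3M\le K$ and $L\ge M$.

Use $K$ single-action arms with $\psi=p=1$ and $b_t=1/4$. Take

$$\Delta=\frac1{200}\sqrt{M/L}\in\Big[\frac{M}{200\sqrt T},\frac1{200}\Big].$$

Proposition 6 gives an instance and a map $\phi$ with expected regret at least $M\sqrt T/(8000D^3)$.

Now draw all the Bernoulli rewards of this instance in advance. The action in period $t$ is independent of that period's draws. So the regret of $\phi$ measured on the drawn table has the same expectation. Some fixed table in $\{0,1\}^{T\times K}$ attains at least this value. ∎

### Proof of the lower bound in Theorem 2

Let $M$ be the smallest power of two that is at least $T^{1/(2s+2)}$. Set $\Delta=c_0M^{-s}$ for a small absolute constant $c_0\le1/200$. Since $L\le M^{2s+1}$, the condition on $\Delta$ in Proposition 6 holds.

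Divide $P$ into $3M$ equal cells, one per arm. On cell $a$ place a smooth bump $\psi_a$ with values in $[0,1]$, supported in the interior of the cell and equal to $1$ at its center. Take all bumps to be rescalings of one function. Associate the $M$ slots with the first $M$ cells, and define

$$r(p,q)=\frac q4+\Delta\sum_{a,\ell}u^\ell(a)\,\psi_a(p)\,\psi_\ell(q),\qquad \lambda(p,q)=\frac{r(p,q)}p .$$

The summands have disjoint supports. Hence the partial derivatives of the second term of order $k\le s$ are at most $C\Delta M^k\le Cc_0$ in absolute value.

For small $c_0$, the stated derivative bounds therefore hold and $\lambda\in[1/8,3/4]$. Also $\partial_q\lambda>0$, and $\partial_p\lambda=(p\,\partial_pr-r)/p^2<0$ because $r\ge1/8$.

The rival charges the center of cell $\ell$ during a live slot $\ell$, and charges $1/2$ in dead periods. The firm's revenue then has the form (3), with $b_t=q_t/4$ and $p(x)=x$. The rival's price reveals only the current slot and whether it is live. Proposition 6 gives regret at least

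$$\frac{\Delta T}{40D^3}\ge c\,\frac{T^{(s+2)/(2s+2)}}{\log^3T}.\qquad∎$$

## 4. Upper bounds

We treat deviations as experts and play a stationary distribution, following [18, 19, 3]. The next lemma adapts the Exp4 algorithm [1] with implicit exploration [16].

**Lemma 7.** Let $X$ be finite, let $\Phi$ be a family of maps $X\to X$, and suppose all $r_t$ lie in a class $\mathcal R$. Suppose that for every distribution $w$ on $\Phi$ there are distributions $\pi$ and $(\xi_\phi)_{\phi\in\Phi}$, supported on a common set of at most $m$ actions, such that

$$\pi=\sum_\phi w_\phi\xi_\phi,\qquad \langle\pi,r\circ\phi-r\rangle\le2\langle\xi_\phi-\pi,r\rangle\quad\text{for all } r\in\mathcal R,\ \phi\in\Phi.\tag{4}$$

Let $\Lambda=\log(3|\Phi|/\delta)$. Then some algorithm has $\max_\phi\mathrm{Reg}(\phi)\le15\sqrt{mT\Lambda}$ with probability at least $1-\delta$. The bound holds simultaneously for all initial segments of the horizon.

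*Proof.* Assume $\Lambda\le T$, since otherwise the claim is trivial. Let $\eta=\sqrt{\Lambda/(mT)}$, and start with uniform weights.

In period $t$, obtain $\pi_t$, $\xi_{t,\phi}$ and their common support set $S_t$ from $w_t$. Draw $x_t\sim\pi_t$, and update

$$\hat\ell_t(x)=\frac{(1-Y_t)\mathbf 1\{x_t=x\}}{\pi_t(x)+\eta},\qquad w_{t+1,\phi}\propto w_{t,\phi}\,e^{-\eta\langle\xi_{t,\phi},\hat\ell_t\rangle}.$$

By Jensen's inequality and (4),

$$\sum_\phi w_{t,\phi}\langle\xi_{t,\phi},\hat\ell_t\rangle^2\le\langle\pi_t,\hat\ell_t^{\,2}\rangle\le\|\hat\ell_t\|_1.$$

Also $\langle\pi_t,\hat\ell_t\rangle=1-Y_t-\eta\|\hat\ell_t\|_1$. The standard exponential-weights inequality for nonnegative losses therefore gives, for every $\phi$,

$$\sum_t\big(1-Y_t-\langle\xi_{t,\phi},\hat\ell_t\rangle\big)\le\frac\Lambda\eta+\frac{3\eta}2\sum_t\|\hat\ell_t\|_1.\tag{5}$$

Let $\ell_t=1-r_t$. For a predictable $\alpha_t\in[0,1]^X$, put $z_t=\eta\alpha_t(x_t)(1-Y_t)/\pi_t(x_t)$. Then

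$$\eta\langle\alpha_t,\hat\ell_t\rangle\le \frac{z_t}{1+z_t}\le\log(1+z_t),$$

and the conditional mean of $z_t$ is at most $\eta\langle\alpha_t,\ell_t\rangle$. So $\exp\big(\eta\sum_t\langle\alpha_t,\hat\ell_t-\ell_t\rangle\big)$ is a supermartingale. By Ville's inequality, except with probability $e^{-\Lambda}$, all partial sums satisfy

$$\sum_t\langle\alpha_t,\hat\ell_t-\ell_t\rangle\le\Lambda/\eta .$$

Apply this with $\alpha_t=\xi_{t,\phi}$ for each $\phi$, and with $\alpha_t=\mathbf 1_{S_t}$. Then (5) yields

$$\sum_t\big(\langle\xi_{t,\phi},r_t\rangle-Y_t\big)\le\frac{2\Lambda}\eta+\frac32(\eta mT+\Lambda)\le5\sqrt{mT\Lambda}.$$

Finally, by (4), the variables

$$r_t(\phi(x_t))-r_t(x_t)-2\big(\langle\xi_{t,\phi},r_t\rangle-Y_t\big)$$

have nonpositive conditional means. They lie in $[-3,3]$. By the maximal Azuma–Hoeffding inequality, their partial sums are at most $\sqrt{18T\Lambda}$, except with probability $e^{-\Lambda}$. A union bound over $2|\Phi|+1$ events finishes the proof. ∎

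### Proof of the upper bounds in Theorem 2

Take any $K$ actions, and let $\Phi$ contain all maps. Let $\pi$ be stationary for the chain $x\mapsto\phi(x)$ with $\phi\sim w$. Let $\xi_\phi$ be the equal mixture of $\pi$ and its image under $\phi$. Then (4) holds with $m=K$. Lemma 7 recovers the known bound $\mathbb E\,\mathrm{Swap}=O(K\sqrt{T\log K})$.

Use an equally spaced grid that includes the endpoints of $P$. If demand is nonincreasing, rounding a target price down loses $O(1/K)$ per period. Take $K=\lceil T^{1/4}\rceil$.

Now suppose $|r_t''|\le1$. For each played price $p$, a maximizer of $\sum_{t:p_t=p}r_t$ is an endpoint or a critical point. Rounding it to the grid thus loses $O(1/K^2)$ per period on average. Take $K=\lceil T^{1/6}\rceil$. ∎

### Concave rewards

For concave rewards, logarithmically many prices suffice in each period. We contract each proposed price toward a center, as in the kernel method for external regret [6]. The additional requirement here is that the distribution of play be stationary and have the correct mean at the same time.

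**Lemma 8.** For concave functions on $X=\{0,\dots,N\}$ and any $\Phi$, condition (4) holds with $m\le4\log_2N+6$.

*Proof.* For a center $k\in X$, define a Markov kernel $Q_k$. Let $Q_k(k,\cdot)$ be the point mass at $k$. For $y\ne k$, let $d$ be the largest power of two not exceeding $|y-k|$, and let $z=k+d\,\mathrm{sign}(y-k)$. Then $Q_k(y,\cdot)$ puts mass $|y-k|/(2d)<1$ on $z$ and the rest on $k$.

Concavity gives $r(z)-r(k)\ge\frac d{|y-k|}(r(y)-r(k))$. Therefore

$$\langle Q_k(y,\cdot),r\rangle\ge\tfrac12r(k)+\tfrac12r(y).\tag{6}$$

For fixed $k$, all these distributions are supported on a common set of at most $2\log_2N+3$ points.

Consider the chain that, from $x$, draws $\phi\sim w$ and then moves according to $Q_k(\phi(x),\cdot)$. Let $\pi^k$ be a stationary distribution, and define

$$\xi^k_\phi=\sum_x\pi^k(x)\,Q_k(\phi(x),\cdot).$$

Stationarity says that $\sum_\phi w_\phi\xi_\phi^k=\pi^k$.

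Let $d_k=\mathrm{mean}(\pi^k)-k$. Since $d_0\ge0\ge d_N$, there is $k<N$ with $d_k\ge0\ge d_{k+1}$. Choose $\alpha\in[0,1]$ with $\alpha d_k+(1-\alpha)d_{k+1}=0$, and set

$$\pi=\alpha\pi^k+(1-\alpha)\pi^{k+1},\qquad \xi_\phi=\alpha\xi_\phi^k+(1-\alpha)\xi_\phi^{k+1}.$$

The first part of (4) and the support bound hold.

The mean of $\pi$ is $\alpha k+(1-\alpha)(k+1)$. Jensen's inequality for the piecewise-linear interpolation of $r$ gives

$$\langle\pi,r\rangle\le\alpha r(k)+(1-\alpha)r(k+1).$$

Combining this with (6),

$$2\langle\xi_\phi,r\rangle\ge\alpha r(k)+(1-\alpha)r(k+1)+\langle\pi,r\circ\phi\rangle\ge\langle\pi,r\rangle+\langle\pi,r\circ\phi\rangle .$$

This is the second part of (4). ∎

### Proof of Theorem 3

Rescale $P$ to $[0,N]$ and play only integers. Round a target $y$ up if $y\le N/2$, and down otherwise. The result is $(1-\gamma)y+\gamma e$, where $e$ is the farther endpoint and $\gamma\le2/N$. For a concave function with values in $[0,1]$, rounding therefore loses at most $2/N$.

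*Part 1.* Take $N=T$, and apply Lemmas 7 and 8 to the rounded maps.

*Part 2.* Again take $N=T$. An interval deviation acts as $x\mapsto ax+b$ on one of $O(N^2)$ sets of consecutive grid points. Its rounded values are determined by the signs of $ax+b-k$, for $x\in X$ and $k\in X\cup\{N/2\}$.

These expressions define $O(N^2)$ lines in the $(a,b)$-plane, so they have $O(N^4)$ sign patterns. There are thus $O(N^6)$ rounded maps, and Lemmas 7 and 8 give the bound. The maps can be enumerated, and the stationary distributions computed, in polynomial time.

*Part 3.* Use all maps on the grid, so that $\log|\Phi|=K\log K$. This gives $O(\sqrt{KT}\log K)$ on the menu. On $P$, rounding adds $O(T/K)$, or $O(T/K^2)$ when $|r_t''|\le1$. Take $K=\lceil T^{1/3}\rceil$ or $K=\lceil T^{1/5}\rceil$, respectively. ∎

The horizon need not be known. Restart the algorithm of part 2 on epochs of length $2^k$ with $\delta=2^{-k}$. Interval regret is subadditive over epochs, so Borel–Cantelli gives $\mathrm{Int}=O(\sqrt T\log T)$ almost surely.

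## 5. Proof of Theorem 4

When firms randomize independently, each faces our model with $r_t=r_i(\cdot,p_{-i,t})$. Theorem 3 thus applies to each firm separately. Parts 1 and 2 below are deterministic.

### Part 1

Let $\nu$ be a weak limit point of the empirical distributions. Fix $i$ and $y$, and consider the signed measure

$$A\mapsto\int\mathbf 1\{p_i\in A\}\,\big[r_i(y,p_{-i})-r_i(p)\big]\,d\nu .$$

By weak convergence, it is nonpositive on every interval whose boundary in $P$ has zero marginal mass. By monotone limits it is nonpositive on relatively open sets, and by regularity on all Borel sets.

Summing over $y$ shows that no measurable deviation with finitely many values is profitable. Uniform continuity extends this to all measurable deviations. ∎

### Part 2

A Nash equilibrium $p^*$ exists by concavity. Write $e=p-p^*$, and let $n(s)=\#\{t:\|e_t\|_\infty>s\}$. We use the equilibrium condition $\partial_ir_i(p^*)(y-p_i^*)\le0$ for $y\in P$.

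*Step 1: few periods are far from equilibrium.* This is a quantitative form of iterated dominance [15]. Let $\rho=\mu/(4\beta)$. Suppose $\|e\|_\infty\le s$ and $e_i\ge(1-2\rho)s$. If $\bar J$ is the average of $J$ on the segment from $p^*$ to $p$, then

$$-\partial_ir_i(p)\ge\sum_j\bar J_{ij}e_j\ge\mu s-\bar J_{ii}(s-e_i)\ge\mu s/2.$$

Consider the interval deviation that caps firm $i$'s price at $p_i^*+(1-2\rho)s$. In periods with $\|e_t\|_\infty\le s$ it never loses. It gains at least $\mu\rho s^2/2$ in those periods that also have $e_{i,t}>(1-\rho)s$. In every period with $\|e_t\|_\infty>s$ it loses at most $1$.

The total gain is at most $R$. The same argument applies to price floors. Summing over firms,

$$n((1-\rho)s)\le n(s)+\frac{4F\,(R+n(s))}{\mu\rho s^2}.$$

Since $n(1)=0$, finitely many iterations give $n(s_0)\le C(s_0)R$ for every fixed $s_0>0$. The constant also depends on $F,\mu,\beta$.

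*Step 2: squared distance.* By continuity, choose $s_0$ so that on $B=\{p\in P^F:\|e\|_\infty\le s_0\}$ the numbers $a_i=\min_BJ_{ii}$ and $b_{ij}=\max_B|J_{ij}|$ satisfy

$$a_i-\sum_{j\ne i}b_{ij}\ge\mu/2.$$

Put $R'=R+n(s_0)$. Under the additional hypothesis in the theorem we may take $s_0=1$, and then $R'=R$.

Move every price of firm $i$ a fraction $\kappa=\mu/(2\beta)$ toward $p_i^*$. For $p\in B$, Taylor's theorem bounds the gain from below by

$$-\kappa e_i\,\partial_ir_i(p)-\frac{\beta\kappa^2e_i^2}2\ \ge\ \kappa\Big[(a_i-\mu/4)e_i^2-\sum_{j\ne i}b_{ij}|e_i||e_j|\Big].$$

Let $E^2=\max_i\sum_{t:p_t\in B}e_{i,t}^2$. Sum the last display for a maximizing $i$ and apply Cauchy–Schwarz. This gives $\kappa\mu E^2/4\le R'$, so

$$E^2\le8\beta R'/\mu^2.$$

Periods outside $B$ add at most $n(s_0)$ to each sum of squares.

*Step 3: best-response regret.* For $p\in B$, strong concavity and the equilibrium condition give

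$$\max_yr_i(y,p_{-i})-r_i(p_i^*,p_{-i})\le\frac1{2\mu}\Big(\sum_{j\ne i}b_{ij}|e_j|\Big)^2.$$

Since $\sum_{j\ne i}b_{ij}\le a_i\le\beta$, the sum over periods in $B$ is at most $\beta^2E^2/(2\mu)$. Other periods contribute at most $n(s_0)$. Regret against the constant price $p_i^*$ is at most $R$. Altogether,

$$\mathrm{BR}_i\le(1+4\beta^3/\mu^3)R'.\qquad∎$$

### Part 3

We use the uninformative-price argument of [4]. Let sales be conditionally independent Bernoulli variables with means

$$\lambda_i(p)=\frac{21}{32}-\frac{p_i}2+\frac{\bar p_{-i}}8,$$

where $\bar p_{-i}$ is the average rival price. Then $p_i^*=3/4$ and $\mathrm{BR}_i=\frac12\sum_t(e_{i,t}-\bar e_{-i,t}/8)^2$.

Suppose $\max_i\mathbb E\,\mathrm{BR}_i\le c\sqrt T$. The triangle inequality in $L^2$ gives $\max_i\mathbb E\sum_te_{i,t}^2\le3c\sqrt T$.

Form a second market by adding $\varepsilon(p_1-3/4)$ to $\lambda_1$, where $\varepsilon=T^{-1/4}$. By (1), the divergence between the two laws of the full history is at most $30c$.

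Firm 1's best responses in the two markets always differ by at least $\varepsilon/2$. In either market, its one-period regret is at least a quarter of its squared distance to the best response. So on every history its two regrets sum to at least $\sqrt T/32$.

For small $c$, Markov's and Pinsker's inequalities show that the first regret is below $\sqrt T/64$ with probability at least $1/2$ under the second law. The expected regret in the second market is then at least $\sqrt T/128$. ∎

## 6. Proof of Theorem 5

We let the optimal price drift and add a small hidden perturbation. A learner that stays near one price is overtaken by the drift. A learner that keeps moving cannot learn the perturbation.

Divide $P$ into cells of length $h=1/(2\lceil T^{3/14}\rceil)$, with left endpoints $v_j$. Fix a smooth $\chi$ supported in $(-1,2)$ with $\chi(z)=z$ on $[0,1]$. For independent uniform signs $\sigma_j$, set

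$$f_\sigma(p)=\alpha h^2\sum_j\sigma_j\,\chi\Big(\frac{p-v_j}h\Big).$$

Choose the absolute constant $\alpha>0$ so that $|f_\sigma|\le h^2$, $|f_\sigma'|\le h$ and $|f_\sigma''|\le1$. Define

$$\theta_t=\frac58+\frac t{4T},\qquad r_t(p)=\frac14-\frac{(p-\theta_t)^2}8+\frac{f_\sigma(p)}4 .$$

For large $T$, we have $|r_t'|\le1$ and $-1/2\le r_t''\le0$. The demand $r_t(p)/p$ is decreasing and lies in $[1/8,3/4]$.

Let $n_j(\tau)$ count visits to cell $j$ up to time $\tau$, and let $A_j(\tau)$ be the sum of $r_t'(p_t)$ over those visits. Consider shifting all prices in each visited cell by $A_j(\tau)/n_j(\tau)$. The image of $p$ lies within $h/2$ of $(3p+\bar\theta)/4$ for some $\bar\theta\in[5/8,7/8]$, so it belongs to $P$. By Taylor's theorem, swap regret up to time $\tau$ is at least

$$Z_\tau=\sum_{j:\,n_j(\tau)>0}\frac{A_j(\tau)^2}{2n_j(\tau)}.$$

Let $n_*=2\lfloor h^{-4}/960\rfloor$, which is of order $T^{6/7}$. Probabilities in the two cases below include the choice of $\sigma$.

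**Case 1: with probability at least $1/2$, some cell receives $n_*$ visits.** Compare the first $n_*/2$ visits to that cell with its first $n_*$ visits. The averages of $\theta_t$ differ by at least $n_*/(16T)$. The averages of $p_t$ differ by at most $h$, and those of $f_\sigma'(p_t)$ by at most $2h$.

Since $h=o(n_*/T)$, the averages of $r_t'(p_t)$ differ by at least $n_*/(100T)$. One of them has absolute value at least $n_*/(200T)$. So at some time $\tau$,

$$Z_\tau\ge\frac{n_*}4\Big(\frac{n_*}{200T}\Big)^2\ge cT^{4/7}.$$

Let the environment switch permanently to $r_t\equiv1/4$ once $Z_\tau$ reaches this threshold. This preserves the regret already incurred and proves the theorem in this case.

**Case 2: otherwise.** Use the environment without switching, and evaluate $n_j$ and $A_j$ at time $T$. Then

$$\mathbb E\sum_j\min\{n_j,n_*\}\ge T/2.$$

Fix $\sigma$ and $j$, and let $\sigma'$ be $\sigma$ with sign $j$ flipped. On any fixed history, the two values of $A_j$ satisfy $|A_j^\sigma-A_j^{\sigma'}|=\alpha hn_j/2$.

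The two demands differ by at most $h^2$, and only on cells $j-1$, $j$ and $j+1$. By (1),

$$\mathrm{KL}_j:=\mathrm{KL}(\mathbb P_\sigma\|\mathbb P_{\sigma'})\le10h^4\,\mathbb E_\sigma[n_{j-1}+n_j+n_{j+1}].$$

Moreover,

$$\mathbb P_\sigma\Big(\frac{d\mathbb P_{\sigma'}}{d\mathbb P_\sigma}<\frac14\Big)\le4\int\Big(\sqrt{d\mathbb P_\sigma}-\sqrt{d\mathbb P_{\sigma'}}\Big)^2\le4\,\mathrm{KL}_j .$$

Restricting to the complementary event gives

$$\mathbb E_\sigma|A_j^\sigma|+\mathbb E_{\sigma'}|A_j^{\sigma'}|\ge\frac{\alpha h}8\Big(\mathbb E_\sigma\min\{n_j,n_*\}-4n_*\mathrm{KL}_j\Big).$$

Average over $\sigma$ and sum over $j$:

$$2\,\mathbb E\sum_j|A_j|\ge\frac{\alpha h}8\Big(\frac T2-120\,n_*h^4T\Big)\ge\frac{\alpha hT}{32}.$$

By Cauchy–Schwarz, $Z_T\ge(\sum_j|A_j|)^2/(2T)$. Jensen's inequality then gives $\mathbb EZ_T\ge ch^2T\ge c'T^{4/7}$.

In either case, some fixed $\sigma$ attains the bound. ∎
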